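\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Exa}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}

\def\IR{\mathbb{R}}
\def\IC{\mathbb{C}}
\def\IN{\mathbb{N}}
\def\IS{\mathbb{S}}
\def\K{\mathcal{K}}
\def\B{\mathcal{B}}
\def\I{\mathcal{I}}
\def\G{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\T{\mathcal{T}}
\def\bZ{\mathbf{Z}}
\def\bC{\mathbf{C}}
\def\e{\varepsilon}
\def\ox{\otimes}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\title{$K$-theory of the maximal and reduced Roe algebras for iterated coarse fibrations and Property (H)}
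\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a metric space with bounded geometry which is built by iterating coarse fibrations. We show that if every base coarsely embeds into Hilbert space, then both quotient maps $C^*_{\max}(X)\to C^*(X)$ and $C^*_{u,\max}(X)\to C^*_u(X)$ induce isomorphisms on $K$-theory. The case of two steps solves the CE-by-CE problem of L. Guo, Z. Luo, Q. Wang and Y. Zhang. For the first map, the bases may instead embed into Banach spaces with Property (H), or into Hadamard manifolds of unbounded dimension. In this generality we also prove the coarse Baum--Connes conjecture and its maximal version. In particular, coarse embeddability into a Banach space with Property (H) makes the coarse assembly map bijective, and not only injective.
\end{abstract}

\section{Introduction}

The maximal and reduced $C^*$-algebras of a group often have the same $K$-theory even when they differ as algebras. J. Cuntz \cite{Cuntz} proved this for free groups, and N. Higson and G. Kasparov \cite{HK} for a-T-menable groups. For a discrete metric space $X$ with bounded geometry, the corresponding question is whether the maps
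$$\lambda_*:K_*(C^*_{\max}(X))\to K_*(C^*(X))\quad\text{and}\quad\lambda_*:K_*(C^*_{u,\max}(X))\to K_*(C^*_u(X))$$
for the Roe algebra and the uniform Roe algebra are isomorphisms. Some hypothesis is needed, since the first map is not an isomorphism for expanders of large girth \cite{WY12}.

J. \v{S}pakula and R. Willett \cite{SpW} showed that both maps are isomorphisms if $X$ is \emph{CE}, that is, coarsely embeddable into Hilbert space. L. Guo, Z. Luo, Q. Wang and Y. Zhang \cite{GLWZ} extended this to \emph{A-by-CE coarse fibrations}, where $X$ maps to a CE space with fibres of property A. This covers the relative expanders of G. Arzhantseva and R. Tessera \cite{AT}. Their proof uses property A to show that a twisted algebra has equal maximal and reduced norms, and they asked whether the result survives for \emph{CE-by-CE} coarse fibrations.

Later work has gone in two directions. J. Deng and L. Guo \cite{DG} proved the reduced coarse Baum--Connes conjecture with coefficients for CE-by-CE fibrations whose fibres are uniformly coarsely equivalent to one space. L. Guo, Q. Wang and C. Zhang \cite{GWZ} proved the maximal conjecture for property A fibres over a base with a fibred coarse embedding into Hilbert space. In the other direction, J. Wang, Z. Xie, G. Yu and B. Zhu \cite{WXYZ} proved the coarse Baum--Connes conjecture for spaces which coarsely embed into $\ell^q$, $1\le q<\infty$. For those spaces, L. Guo, K. Li and Q. Wang \cite{GLW} showed that the first map $\lambda_*$ is an isomorphism.

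A much larger class of targets is formed by the Banach spaces with \emph{Property (H)} of G. Kasparov and G. Yu \cite{KY}. It contains the Schatten classes $\mathcal S_q$ with $q<\infty$ and all separable Banach lattices of finite cotype \cite{KY,ChW}; see also \cite{CWZ}. For these targets, and for general Hadamard manifolds, the results known to us concern only injectivity of the coarse assembly map \cite{CWY,ShW}.

We treat both directions together. By a \emph{space} we mean a countable set with a metric of bounded geometry which may take the value $\infty$. A family of metric spaces with uniformly bounded geometry is then one space, with its members at infinite distance from each other. For a map $p:X\to Y$ and $r\in\IN=\{0,1,\dots\}$, we regard the family of subspaces
$$F_r(p)=\bigsqcup_{y\in Y}p^{-1}(B(y,r))$$
as a space in this way. Balls are closed throughout.

\begin{Def}\label{poly}
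Let $\mathcal P$ be a property of spaces. The \emph{poly-$\mathcal P$} spaces form the smallest class such that:
\begin{enumerate}
\item[(1)] a space in which the finite distances are bounded is poly-$\mathcal P$;
\item[(2)] if $p:X\to Y$ is a uniformly expansive map of spaces, $Y$ has $\mathcal P$, and $F_r(p)$ is poly-$\mathcal P$ for every $r\in\IN$, then $X$ is poly-$\mathcal P$.
\end{enumerate}
We write \emph{poly-(H)} when $\mathcal P$ is coarse embeddability into some Banach space with Property (H).
\end{Def}

Taking $p=\mathrm{id}$ shows that a space with $\mathcal P$ is poly-$\mathcal P$. A second application of (2) shows that spaces with an A-by-CE or CE-by-CE coarse fibration are poly-CE. We prove two main theorems.

\begin{Thm}\label{mainCE}
Let $X$ be a discrete metric space with bounded geometry. If $X$ is poly-CE, and in particular if it admits a CE-by-CE coarse fibration, then
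$$\lambda_*:K_*(C^*_{\max}(X))\to K_*(C^*(X))\quad\text{and}\quad\lambda_*:K_*(C^*_{u,\max}(X))\to K_*(C^*_u(X))$$
are isomorphisms.
\end{Thm}

This solves the Problem posed in \cite{GLWZ}. The second theorem also involves the assembly maps
$$\mu_{\max}:\lim_{d\to\infty}K_*(P_d(X))\to K_*(C^*_{\max}(X))\quad\text{and}\quad\mu=\lambda_*\circ\mu_{\max},$$
where $P_d(X)$ is the Rips complex.

\begin{Thm}\label{mainH}
Let $X$ be a discrete metric space with bounded geometry. If $X$ is poly-(H), then $\lambda_*:K_*(C^*_{\max}(X))\to K_*(C^*(X))$, $\mu$ and $\mu_{\max}$ are isomorphisms. More generally, this holds if $X$ is poly-SA, where SA is the spherical property A of Definition \ref{SA}.
\end{Thm}

\begin{Cor}\label{cor}
The coarse Baum--Connes conjecture and the maximal coarse Baum--Connes conjecture hold for:
\begin{enumerate}
\item[(1)] every discrete metric space with bounded geometry which coarsely embeds into a Banach space with Property (H);
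\item[(2)] every discrete metric space with bounded geometry whose finite subsets coarsely embed, with common control functions, into Hadamard manifolds of arbitrary dimensions;
\item[(3)] every countable group with a finite subnormal series each of whose factors is as in (1) or (2).
\end{enumerate}
\end{Cor}

To prove Theorem \ref{mainH}, we twist a $K$-theory class by a slowly varying family of Bott projections, which moves the class into the fibres. This twisting, and the cutting and pasting that follows it, go back to \cite{Yu00,KY,CWY}. The reduction to finite subsets is as in \cite[Chapter 12]{WY} and \cite{WXYZ}. We shrink the embedding to a constant map, in the spirit of the deformations in \cite{HK,GWY,TY}. A related degree argument was used in \cite{BGL} to show that spaces with Property (H) contain no expanders. Our point is that, after this deformation, the twisting can be undone by split exactness alone. No Bott--Dirac operator is needed, and the argument applies directly to the kernel of $\lambda$. For the uniform Roe algebra we instead pull back the proper algebra of J.-L. Tu \cite{Tu} from the base, following the method used for group extensions in \cite{CE}.

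Section 2 introduces spherical property A and gives examples, including a CE-by-CE space to which neither \cite{GLWZ} nor \cite{GLW} applies. Section 3 studies the algebras which obstruct the bijectivity of $\lambda_*$ and $\mu$. Sections 4 and 5 prove the main theorems for Roe algebras and uniform Roe algebras, respectively.

We have not obtained the common strengthening of the two theorems. The proof of Theorem \ref{mainH} uses matrices of unbounded size, which a uniform Roe algebra cannot absorb. We do not know the answer to the following even for subspaces of $\ell^q$ with $q>2$; compare the question on $K$-amenability in \cite{GLW}.

\medskip
\noindent{\bf Problem:} Is $\lambda_*:K_*(C^*_{u,\max}(X))\to K_*(C^*_u(X))$ an isomorphism for every poly-(H) space $X$?

\section{Preliminaries}

Let $X$ be a space, so that $N_r=\sup_x|B(x,r)|$ is finite for every $r<\infty$. Replacing $d$ by $\lceil d\rceil$ changes none of the notions below, so we assume that finite distances are integers. The \emph{components} of $X$ are the classes of points at finite distance from each other. By greedy colouring, $X$ has a partition into $N_r$ sets which are \emph{$r$-separated}, meaning that distinct points of one set are more than $r$ apart.

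A map $p$ is \emph{uniformly expansive} if for each $r<\infty$ there is $s<\infty$ such that $d(x,x')\le r$ implies $d(p(x),p(x'))\le s$. A map $f$ is a \emph{coarse embedding} if there are non-decreasing \emph{control functions} $\rho_\pm:[0,\infty)\to[0,\infty)$, with $\rho_-(t)\to\infty$, such that
$$\rho_-(d(x,x'))\le d(f(x),f(x'))\le\rho_+(d(x,x'))\quad\text{whenever }d(x,x')<\infty.$$
Nothing is required between different components. Thus a family is CE exactly when its members embed with common control functions.

Give the unit sphere $\IS^m\subset\IR^{m+1}$ the Euclidean distance and the base point $*=(0,\dots,0,-1)$. Property A asks for slowly varying probability measures with bounded supports. The next definition replaces measures of mass one by maps of degree one.

\begin{Def}\label{SA}
A space $Y$ has \emph{spherical property A} (SA) if for all $R,\e>0$ there is $S>0$ with the following property. For each finite subset $F$ of a component of $Y$ there are an even integer $m\geq2$ and continuous maps $h_y:[0,1]\times\IS^m\to\IS^m$, $y\in F$, such that:
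\begin{enumerate}
\item[(1)] $\|h_y-h_{y'}\|_\infty\le\e$ if $d(y,y')\le R$;
\item[(2)] $h_y(0,\cdot)$ is independent of $y$ and has degree $\pm1$;
\item[(3)] the open sets $U_y=\{w:h_y(1,w)\ne*\}$ satisfy $U_y\cap U_{y'}=\emptyset$ if $d(y,y')>S$.
\end{enumerate}
\end{Def}

There is no bound on $m$, and none on the modulus of continuity of $h_y$.

A real Banach space $V$ has \emph{Property (H)} \cite{KY} if the following data exist: increasing sequences of finite-dimensional subspaces $V_n\subset V$ and $H_n\subset\ell^2$, with $\dim V_n=\dim H_n$ and $\bigcup V_n$ dense in $V$; and a uniformly continuous map $\psi$ from the unit sphere of $\bigcup V_n$ to that of $\ell^2$ which maps the sphere of each $V_n$ to the sphere of $H_n$ with degree $\pm1$. A \emph{Hadamard manifold} is a complete, simply connected Riemannian manifold of non-positive sectional curvature.

\begin{Pro}\label{HSA}
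A space $Y$ has spherical property A in each of the following cases:
\begin{enumerate}
\item[(a)] $Y$ coarsely embeds into a Banach space with Property (H);
\item[(b)] the finite subsets of $Y$ coarsely embed into Hadamard manifolds with common control functions.
\end{enumerate}
\end{Pro}

\begin{proof}
It suffices to find $S$ and, for each $F$, continuous maps $g_y:[0,1]\times\IR^m\to\IR^m$ with these properties:
\begin{itemize}
\item $|g_y|\ge1$ outside a compact set, and $\|g_y-g_{y'}\|_\infty\le\e/\pi$ if $d(y,y')\le R$;
\item $g_y(0,\cdot)$ is independent of $y$ and has degree $\pm1$ around $0$ on large spheres;
\item the sets $\{|g_y(1,\cdot)|<1\}$ and $\{|g_{y'}(1,\cdot)|<1\}$ are disjoint if $d(y,y')>S$.
\end{itemize}
Indeed, taking the product with $\mathrm{id}_\IR$ preserves these properties, so we can make $m$ even. Let $\kappa:\IR^m\to\IS^m$ send $v$ to $\exp_{-*}(\pi v)$ if $|v|\le1$ and to $*$ otherwise. This map is $\pi$-Lipschitz. The maps $h_y=\kappa\circ g_y$, extended by $*$ to $\IR^m\cup\{\infty\}\cong\IS^m$, then satisfy Definition \ref{SA}.

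(a) After a bounded perturbation, the embedding $f$ takes values in $\bigcup V_n$. Put
$$\Psi(v)=\min\{\|v\|,1\}\,\psi(v/\|v\|),\qquad\Psi(0)=0.$$
For each $a>0$, the map $v\mapsto v/\|v\|$ is Lipschitz on $\{\|v\|\ge a\}$, while $|\Psi(v)|\le\|v\|$ everywhere. Hence $\Psi$ is uniformly continuous. Choose $\delta>0$ such that $\|v-v'\|\le\delta\rho_+(R)$ implies $|\Psi(v)-\Psi(v')|\le\e/\pi$. Then choose $S$ with $\delta\rho_-(S)\ge2$. Given $F$, take a nonzero $V_n$ containing $f(F)$ and define
$$g_y:[0,1]\times V_n\to H_n,\qquad g_y(s,w)=\Psi(w-s\delta f(y)).$$
The set $\{|g_y(1,\cdot)|<1\}$ is the open unit ball about $\delta f(y)$, and the three properties follow.

(b) Choose $\delta>0$ with $\delta\rho_+(R)\le\e/\pi$, and $S$ with $\delta\rho_-(S)\ge2$. Let $f:F\to M\cong\IR^m$ be the given embedding. Fix $o\in M$ and an orthonormal trivialization of $TM$. Let $c_y:[0,1]\to M$ be the geodesic from $o$ to $f(y)$, and put
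$$g_y(s,w)=\delta\exp_w^{-1}(c_y(s)).$$
By non-positive curvature, $\exp_w^{-1}$ is $1$-Lipschitz and $d(c_y(s),c_{y'}(s))\le d(f(y),f(y'))$. Moreover $|g_y(s,w)|=\delta\, d(w,c_y(s))$, and $g_y(0,\cdot)$ has a single zero, which is nondegenerate. The three properties follow again.
\end{proof}

\begin{Exa}\label{groups}
If $\phi:X'\to X$ is a coarse embedding of spaces and $X$ is poly-$\mathcal P$, then so is $X'$. This follows by induction along Definition \ref{poly}, because $\phi$ induces coarse embeddings $F_r(p\circ\phi)\to F_r(p)$.

Now let $p:G\to G/N$ be a quotient map of countable groups with proper left invariant metrics. For fixed $r$, the sets $p^{-1}(B(y,r))$ are left translates of one bounded neighbourhood of $N$, so $F_r(p)$ coarsely embeds into $N$. Hence a group is poly-$\mathcal P$ if it has a finite subnormal series whose factors have $\mathcal P$.
\end{Exa}

The next example is not used in the proofs. Like those of \cite{AT}, it rests on a relative spectral gap.

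\begin{Exa}
We construct a space with a CE-by-CE coarse fibration which has no A-by-CE coarse fibration and no coarse embedding into any $\ell^q$, $1\le q<\infty$.

By \cite{AGS}, the free group $\mathbb F_2$ has finite quotients $Q_n$ whose Cayley graphs form a CE family and have girths $g_n\to\infty$. Let $\Omega_n$ be the set of injections $Q_n\to\{1,\dots,k_n\}$. For fixed $l$, consider a uniformly random homomorphism from $\mathbb F_2$ to the symmetric group on $k$ letters. By the theorem on stable representations in \cite{CGTV}, the resulting representation on the mean-zero functions on injective $l$-tuples converges strongly in probability to the regular representation as $k\to\infty$. Tensor it with $\ell^2(Q_n)$, and use Fell absorption and Kesten's value $\sqrt3/2$. We obtain $k_n$ and an action of $\mathbb F_2$ on $\{1,\dots,k_n\}$ such that the diagonal action on $X_n=Q_n\times\Omega_n$ satisfies
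$$\|M(1-E)\|_{\ell^2(X_n)}\le0.9 .$$
Here $M$ averages over the generators and their inverses, and $E$ averages over $\Omega_n$. The two operators commute.

The group $Q_n$ also acts freely on the coordinate $\Omega_n$ by precomposition, and this commutes with the diagonal action. The generators of the two actions make $X_n$ a graph of degree at most $8$, which is connected by the spectral gap. Let $X$ be the coarse disjoint union of the $X_n$, and let $p$ be the projection to the coarse disjoint union of the $Q_n$.

\emph{The fibres are CE.} A fibre in $X_n$ is a disjoint union of $Q_n$-orbits, each a Cayley graph of $Q_n$. Let $d'$ be the corresponding metric, infinite between different orbits. Then $d\le d'$, with equality when $d<g_n$, because the two actions commute. By \cite[Proposition 2.1]{DaG}, a space is CE if and only if for all $R,\e$ there are unit vectors $\xi_x$ such that $\|\xi_x-\xi_{x'}\|\le\e$ for $d(x,x')\le R$, and $\langle\xi_x,\xi_{x'}\rangle\to0$ uniformly as $d(x,x')\to\infty$. Choose such vectors for $d'$, orthogonal on different orbits. They work for $d$ when $g_n>R$, and on each of the finitely many remaining fibres we use a constant vector. So $F_0(p)$ is CE. Apart from finitely many finite pieces, $F_r(p)$ consists of $r$-neighbourhoods of fibres, so it is CE too.

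\emph{There is no embedding into $\ell^q$.} Since $\ell^1$ coarsely embeds into $\ell^2$, assume $q>1$. By interpolation, $\|M^j(1-E)\|_{\ell^q}\le1/2$ for some $j$ independent of $n$. Hence $\|f-Ef\|_q\le4j\|f-Mf\|_q$ for scalar functions, and therefore for $\ell^q$-valued ones. Let $f:X\to\ell^q$ be uniformly expansive. By Markov's inequality there are $Q_n$-orbits $O_n$ and subsets $W_n\subset O_n$ with
$$|W_n|\ge0.99|O_n|\quad\text{and}\quad\sup_n\diam f(W_n)<\infty.$$
So $f$ is not a coarse embedding.

\emph{There is no A-by-CE fibration.} Otherwise, let $f$ be the composition of such a fibration with the embedding of its base. The family $\{W_n\}$ then has property A. So there are $S$ and probability measures $\xi_x$ on $W_n\cap B(x,S)$, $x\in W_n$, with $\|\xi_x-\xi_{x'}\|_1\le1/2$ for neighbours. Put $\xi_x=\delta_x$ on $O_n\setminus W_n$. The sum of $\|\xi_x-\xi_{x'}\|_1$ over the $2|O_n|$ edges of $O_n$ is at most $1.08|O_n|$. On the other hand, a finite set $K$ in the $4$-regular tree has at least $2|K|$ boundary edges. Once $g_n>2S+2$, this applies to the superlevel sets of each function $x\mapsto\xi_x(z)$. The same sum is then at least $2|O_n|$, a contradiction.
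\end{Exa}

\section{The obstruction algebras}

In this section we define two algebras $J$ and $L$, whose $K$-theories obstruct the bijectivity of $\lambda_*$ and $\mu$. We then reduce their study to families of finite subsets. Tensor products of $C^*$-algebras are minimal, and $\K=\K(H)$ for a separable infinite-dimensional Hilbert space $H$.

\begin{Def}
A \emph{system} over a space $X$ is a countable family $\bZ=(Z_i,A_i)_{i\in I}$, where $Z_i$ is a subset of a component of $X$ and $A_i$ is a stable $C^*$-algebra. It is a \emph{finite system} if each $Z_i$ is finite. For a family $\bC=(C_i)$ of $C^*$-algebras, put $\bZ\ox\bC=(Z_i,A_i\ox C_i)$.

Let $\IC[\bZ]$ be the $*$-algebra of families $T=(T_i)$ of matrices $T_i:Z_i\times Z_i\to A_i$ whose entries and propagations are bounded uniformly in $i$. Its completion in the \emph{spatial norm}, the supremum of the norms on the modules $\ell^2(Z_i)\ox A_i$, is $C^*(\bZ)$. Its enveloping $C^*$-algebra is $C^*_{\max}(\bZ)$. We put
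$$J(\bZ)=\ker\big(\lambda:C^*_{\max}(\bZ)\to C^*(\bZ)\big).$$
\end{Def}

The next lemma shows that the enveloping algebra exists. Define $\M[\bZ]$ in the same way as $\IC[\bZ]$, but with entries in the multiplier algebras $M(A_i)$.

\begin{Lem}\label{extend}
The algebra $\M[\bZ]$ is spanned by unitaries, and every $*$-representation of a $*$-ideal of $\M[\bZ]$ extends to $\M[\bZ]$. If $T\in\IC[\bZ]$ has propagation at most $r$, then $\|T\|_{\max}\le2N_r\sup\|T_i(x,x')\|$.
\end{Lem}

\begin{proof}
Join distinct points of $Z_i$ at distance at most $r$. The edges of this graph split into fewer than $2N_r$ matchings. So an element of propagation at most $r$ is a sum of at most $2N_r$ terms $av$, where $v$ is a permutation matrix of bounded propagation and $a$ is diagonal, with nonzero entries taken from the given element. The diagonal elements form a unital $C^*$-algebra, so unitaries span $\M[\bZ]$.

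Let $\pi$ be a representation of a $*$-ideal. For a unitary $u$, the rule $\sum\pi(T_k)\xi_k\mapsto\sum\pi(uT_k)\xi_k$ preserves inner products. By linearity, the same rule defines a bounded operator on the essential subspace of $\pi$ for every element of $\M[\bZ]$. This is the required extension. Applying it to the ideal $\IC[\bZ]$ and using the decomposition above gives the estimate.
\end{proof}

For $Z\subset X$, let $\Sigma(Z)$ be the set of finitely supported probability measures on $Z$ with rational values. Enumerate $X$, and sort the elements of $\Sigma(Z)$ by the first point of their support. An adjointable operator $T$ on $\ell^2(\Sigma(Z))\ox A$ thus has \emph{blocks} $T_{xx'}$, $x,x'\in Z$. Its \emph{propagation} and its \emph{width} are the suprema of
$$\diam(\supp\xi\cup\supp\eta)\quad\text{and}\quad\|\xi-\eta\|_1,$$
respectively, over the pairs with $T(\xi,\eta)\ne0$. It is \emph{supported in} $W\subset X$ if all these pairs lie in $\Sigma(W)\times\Sigma(W)$.

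\begin{Def}
Let $\mathcal L[\bZ]$ be the $*$-algebra of families $g=(g_i)$ of functions from $[0,\infty)$ to the adjointable operators on $\ell^2(\Sigma(Z_i))\ox A_i$ such that:
\begin{enumerate}
\item[(1)] $g(0)=0$, and $g$ is bounded and uniformly continuous for the norm $\sup_i\|\cdot\|$;
\item[(2)] every block of every $g_i(t)$ is compact;
\item[(3)] the propagation of $g_i(t)$ is bounded uniformly in $i$ and $t$;
\item[(4)] the width of $g_i(t)$ tends to $0$ as $t\to\infty$, uniformly in $i$.
\end{enumerate}
Its completion in the \emph{spatial norm} $\sup_{i,t}\|g_i(t)\|$ is $L(\bZ)$.
\end{Def}

Let $X$ be a metric space, and consider the system with the single member $(X,\K)$. Then $J(X,\K)$ is the kernel of $C^*_{\max}(X)\to C^*(X)$. The algebra $L(X,\K)$ is the inductive limit of Yu's algebras $C^*_{L,0}(P_d(X))$, modelled on the rational points of the Rips complexes. Each of these is the kernel of evaluation at zero on the localization algebra, and in the limit this evaluation induces $\mu$; see \cite{Yu97,QR} and \cite[Chapters 6 and 7]{WY}. Therefore
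\begin{equation}\label{criterion}
\begin{aligned}
\lambda_*\text{ is bijective}&\iff K_*(J(X,\K))=0,\\
\mu\text{ is bijective}&\iff K_*(L(X,\K))=0.
\end{aligned}
\end{equation}

We handle the two cases together. From now on, $(\B[\bZ],B(\bZ),D(\bZ))$ denotes either
$$(\IC[\bZ],\,C^*_{\max}(\bZ),\,J(\bZ))\quad\text{or}\quad(\mathcal L[\bZ],\,L(\bZ),\,L(\bZ)).$$
In both cases $\B[\bZ]$ is dense in $B(\bZ)$, and $D(\bZ)$ is a closed ideal of $B(\bZ)$. We use three common features.
\begin{enumerate}
\item[(F1)] A family of $*$-homomorphisms $A_i\to A_i'$, applied to entries or blocks, induces $*$-homomorphisms on $\B$, $B$ and $D$.
\item[(F2)] Bounded families $a_{i,x}\in M(A_i)$, $x\in Z_i$, act as (block) diagonal multipliers of $\B[\bZ]$ and $B(\bZ)$, and hence of every closed ideal of $B(\bZ)$.
\item[(F3)] For $T\in\B[\bZ]$ there are $r,c>0$ with the following property. For every family $\bC$ of unital $C^*$-algebras and every bounded family $P=(P_{i,x})$ with $P_{i,x}\in C_i$, we have in $B(\bZ\ox\bC)$
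$$\|[T\ox1,1\ox P]\|\le c\,\sup\{\|P_{i,x}-P_{i,x'}\|:i\in I,\ d(x,x')\le r\}.$$
\end{enumerate}
For (F3), let $r$ bound the propagation of $T$. The commutator has entries or blocks $T_{xx'}\ox(P_{i,x'}-P_{i,x})$. So the estimate of Lemma \ref{extend} applies; it holds for block matrices by the same decomposition.

We also use a standard fact of $K$-theory \cite[Section 2.7]{WY}. If $\phi:A\to A'$ is a $*$-homomorphism and $v\in M(A')$ is a partial isometry with $v^*v\phi(a)=\phi(a)$ for all $a$, then $\Ad v\circ\phi$ and $\phi$ induce the same map.

\begin{Def}
A space $X$ is \emph{$D$-acyclic} if $K_*(D(\bZ))=0$ for every finite system $\bZ$ over $X$.

A $*$-ideal $\I\subset\B[\bZ]$ is \emph{exhausted} by systems $\bZ^r$ if it is an increasing union of $*$-subalgebras which are isomorphic to the $\B[\bZ^r]$, isometrically for the spatial norms.
\end{Def}

\begin{Lem}\label{ideals}
For a $*$-ideal $\I\subset\B[\bZ]$, put $D_\I=D(\bZ)\cap\overline\I$, with closure taken in $B(\bZ)$.
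\begin{enumerate}
\item[(1)] $D_\I\cap D_{\I'}=D_{\I\cap\I'}$.
\item[(2)] If $\I$ is exhausted by systems $\bZ^r$, then $D_\I\cong\varinjlim D(\bZ^r)$.
\item[(3)] If $D_1,\dots,D_l$ are closed ideals in a $C^*$-algebra and the intersection of every nonempty subfamily has zero $K$-theory, then $K_*(D_1+\dots+D_l)=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The intersection of two closed ideals is the closed span of their products, and $\I\I'\subset\I\cap\I'$.

(2) This is immediate for $L$. For $J$, each $\IC[\bZ^r]$ is spanned by products of two of its elements, by the decomposition in Lemma \ref{extend}. Hence $\I=\I^2$, and so $\I$ is an ideal of $\M[\bZ]$. By Lemma \ref{extend}, $\overline\I$ is the enveloping $C^*$-algebra of $\I$, which is $\varinjlim C^*_{\max}(\bZ^r)$. The closure of $\I$ in $C^*(\bZ)$ is $\varinjlim C^*(\bZ^r)$. Inductive limits preserve short exact sequences, which gives the claim.

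(3) Use induction on $l$, the Mayer--Vietoris sequence, and the distributivity of the lattice of closed ideals.
\end{proof}

\begin{Pro}\label{reduction}
If a discrete metric space $X$ with bounded geometry is $D$-acyclic, then $K_*(D(X,\K))=0$.
\end{Pro}

\begin{proof}
Fix $o\in X$. Let $W_0$ be the set of $x$ for which $\lfloor\sqrt{d(o,x)}\rfloor$ is even, and let $W_1$ be its complement. For $r\ge1$, let $W_0^r,W_1^r$ be their $r$-neighbourhoods and put $W_2^r=W_0^r\cap W_1^r$. Let $\I_k$ be the $*$-ideal of elements of $\B[X,\K]$ which are supported in $W_k^r$ for some $r$. Then $\I_0\cap\I_1=\I_2$.

Split $W_k^r$ into the classes of the equivalence relation generated by $d(x,x')\le r$. On $W_k^r$, the function $d(o,\cdot)$ omits arbitrarily long intervals of positive numbers, so these classes are finite. With coefficients $\K$ they form a finite system $\bZ_k^r$. An element of propagation at most $r$ supported in $W_k^r$ is a direct sum over the classes. So the $\bZ_k^r$ exhaust $\I_k$, and $K_*(D_{\I_k})=0$ by Lemma \ref{ideals}(2).

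Finally, each $a\in D(X,\K)$ equals $\chi_{W_0}a+\chi_{W_1}a$, which lies in $D_{\I_0}+D_{\I_1}$. Parts (1) and (3) of Lemma \ref{ideals} finish the proof.
\end{proof}

\begin{Pro}\label{bounded}
A space in which the finite distances are bounded is $D$-acyclic.
\end{Pro}

\begin{proof}
Let $\bZ$ be a finite system. The sizes $|Z_i|$ are bounded, so $\IC[\bZ]=\prod_iM_{Z_i}(A_i)$ is already a $C^*$-algebra, and $J(\bZ)=0$.

For $L$ we use a version of the Eilenberg swindle of \cite{Yu97}. All estimates are uniform in $i$, which we omit. Write $A=A'\ox\K(H)$, and fix $\xi_0\in\Sigma(Z)$. For $k,n\in\IN$ put
$$\theta_{k,n}=\max\Big\{0,\,1-\frac{2k}{n+1}\Big\},\qquad f_{k,n}(\xi)=\theta_{k,n}\xi+(1-\theta_{k,n})\xi_0.$$
Each $f_{k,n}$ is $1$-Lipschitz on $\Sigma(Z)$, and $f_{0,n}=\mathrm{id}$. The four maps $f_{k',n'}$ with $k'\in\{k,k+1\}$ and $n'\in\{n,n+1\}$ are uniformly within $6/(n+1)$ of each other.

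Choose isometries $s_{k,n,\xi}$ of $H$ with mutually orthogonal ranges. Define isometries of $\ell^2(\Sigma(Z))\ox H$ by
\begin{align*}
V_{k,n}(\delta_\xi\ox\zeta)&=\delta_{f_{k,n}(\xi)}\ox s_{k,n,\xi}\zeta,\\
V_k(t)&=\cos\tfrac{\pi(t-n)}2\,V_{k,n}+\sin\tfrac{\pi(t-n)}2\,V_{k,n+1}\qquad(n\le t\le n+1).
\end{align*}
The paths $V_k$ are $\pi/2$-Lipschitz. For $k\ne k'$, the ranges of $V_k(t)$ and $V_{k'}(t')$ are orthogonal for all $t,t'$. Extend $g\in\mathcal L[\bZ]$ by zero to negative times, and put
$$\alpha(g)(t)=\sum_{k\ge0}V_k(t)\,g(t-k)\,V_k(t)^*.$$
The sum is finite for each $t$. By orthogonality it is bounded and uniformly continuous. Let $t\in[n,n+1]$. The terms with $2k\ge n+2$ have width zero. For the other terms $t-k\ge(n-1)/2$, and the width exceeds that of $g(t-k)$ by at most $6/(n+1)$. So $\alpha$ defines an endomorphism of $L(\bZ)$.

The isometry $V_0$ and the partial isometry $W(t)=\sum_kV_{k+1}(t)V_k(t)^*$ are Lipschitz in $t$, and their widths tend to zero. So they are multipliers of $L(\bZ)$, and $W^*W\alpha(g)=\alpha(g)$. The shift $\sigma(g)(t)=g(t-1)$ is homotopic to the identity, and $\alpha$ is the orthogonal sum
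$$\alpha=\Ad V_0+\Ad W\circ\alpha\circ\sigma.$$
Thus $\alpha_*=\mathrm{id}+\alpha_*$, and $K_*(L(\bZ))=0$.
\end{proof}

\section{The proof of the main theorems for Roe algebras}

The aim of this section is the following result. It assumes nothing about the fibres beyond what is necessary.

\begin{Thm}\label{fibering}
Let $p:X\to Y$ be a uniformly expansive map of spaces, where $Y$ has spherical property A. Let $D$ be $J$ or $L$. Then $X$ is $D$-acyclic if and only if $F_r(p)$ is $D$-acyclic for every $r\in\IN$.
\end{Thm}

We first draw the consequences.

\begin{proof}[Proof of Theorem \ref{mainH} and Corollary \ref{cor}]
By Proposition \ref{bounded} and Theorem \ref{fibering}, every poly-SA space is both $J$-acyclic and $L$-acyclic. By Proposition \ref{reduction} and \eqref{criterion}, $\lambda_*$ and $\mu$ are isomorphisms, and hence so is $\mu_{\max}$. Poly-(H) spaces are poly-SA by Proposition \ref{HSA}. The corollary follows from Proposition \ref{HSA} and Example \ref{groups}.
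\end{proof}

The proof of Theorem \ref{fibering} needs a form of Bott periodicity which allows spheres of unbounded dimension. A family $P=(P_i)$ of projections $P_i\in C_i$ gives $*$-homomorphisms $a\mapsto a\ox P_i$. We denote the induced map by
$$K_*(D(\bZ))\to K_*(D(\bZ\ox\bC)),\qquad z\mapsto z\times P.$$
It is additive for orthogonal sums. It depends only on the Murray--von Neumann classes of the $P_i$, since any family of partial isometries is a multiplier by (F2).

\begin{Lem}\label{Bott}
Let $\bZ$ be a finite system and let $C_i=C(\IS^{m_i},M_{k_i})$, with $m_i\ge2$ even. Let $P_i,Q_i\in C_i$ be projections such that $[P_i]-[Q_i]$ generates $\widetilde K^0(\IS^{m_i})$. If $z\times P=z\times Q$, then $z=0$.
\end{Lem}

\begin{proof}
By the universal coefficient theorem, some class in $KK(C_i,\IC)$ pairs to $1$ with $[P_i]-[Q_i]$. Represent it by a Cuntz pair, that is, by $*$-homomorphisms $\pi_i^\pm:C_i\to M(\K)$ which agree modulo $\K$. Let $E_i$ be the unitization of
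$$\{(c,T)\in C_i\oplus M(\K):T-\pi_i^+(c)\in\K\}.$$
There is an extension $0\to\K\xrightarrow{j}E_i\to C_i^+\to0$, where $C_i^+$ is the unitization of $C_i$. It has two splittings, given on $C_i$ by $s^\pm(c)=(c,\pi_i^\pm(c))$. The value of the pairing means that
$$(s^+_*-s^-_*)([P_i]-[Q_i])=[j(e)]\in K_0(E_i),$$
where $e$ is a projection of rank one. So for suitable integers $n_i$ we have equivalences
$$s^+(P_i)\oplus s^-(Q_i)\oplus1_{n_i}\ \sim\ s^+(Q_i)\oplus s^-(P_i)\oplus j(e)\oplus1_{n_i}\quad\text{in }E_i\ox\K.$$
The hypothesis and (F1) give $z\times s^\pm(P)=z\times s^\pm(Q)$. Cancelling, we obtain $z\times(j(e)\ox e)=0$ in $K_*(D(\bZ\ox\mathbf E\ox\K))$.

The sequence
$$0\to\B[\bZ\ox\K\ox\K]\to\B[\bZ\ox\mathbf E\ox\K]\xrightarrow{q}\B[\bZ\ox\bC^+\ox\K]\to0$$
is exact and is split by $s^+$. Applying the continuous map $\mathrm{id}-s^+q$ shows that the kernel of $q$ on the completion $B$ is the closure of the first term. By Lemma \ref{ideals}(2), applied to a constant sequence of systems, the corresponding sequence for $D$ is split exact. So $j$ is injective on its $K$-theory, and $z\times(e\ox e)=0$ in $K_*(D(\bZ\ox\K\ox\K))$.

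Since $A_i$ is stable, there is an isomorphism $A_i\ox\K\ox\K\cong A_i$ which turns $a\mapsto a\ox e\ox e$ into conjugation by an isometry of $M(A_i)$. By (F2), these conjugations induce the identity on $K_*(D(\bZ))$. Hence $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibering}]
A finite system over $F_r(p)$ is also a finite system over $X$, which proves one implication. Conversely, assume that every $F_r(p)$ is $D$-acyclic. Let $\bZ$ be a finite system over $X$, and let $z\in K_*(D(\bZ))$.

\medskip
\noindent\emph{Step 1: twisting by slowly varying projections.}
Represent $z$ by a unitary $u=1+a$ with $a\in\mathcal S\ox D(\bZ)$, where $\mathcal S$ is $M_k$ or $C_0(\IR,M_k)$ according to the degree. The factor $\mathcal S$ is carried along unchanged, and (F3) holds for finite sums of elementary tensors. We therefore omit $\mathcal S$ from the notation.

Choose $T\in\B[\bZ]$ with $\|a-T\|<1/40$. Let $r_0,c$ be the constants of (F3) for $T$, and put $\e=1/(20c)$. For unital algebras $C_i$, call a family $P$ of projections $P_{i,x}\in C_i$ \emph{flat} if
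$$\|P_{i,x}-P_{i,x'}\|\le\e\quad\text{whenever }d(x,x')\le r_0.$$
If $P$ is flat, then $\|[a\ox1,P]\|\le1/10$, whatever the algebras $C_i$ are. Put
$$u_P=1+P(a\ox1)P\ \in\ 1+D(\bZ\ox\bC).$$
Both $u_P^*u_P$ and $u_Pu_P^*$ are within $1/100$ of $1$. So $u_P$ is invertible with $\|u_P^{-1}\|<2$, and it defines a $K$-theory class $[u_P]$. For flat families these classes obey four rules.
\begin{enumerate}
\item[(i)] If $P_{i,x}$ is independent of $x$, then $[u_P]=z\times P$.
\item[(ii)] If $\|P-P'\|\le1/10$, then $[u_P]=[u_{P'}]$, because $\|u_P-u_{P'}\|\le2/5$.
\item[(iii)] Conjugating $P$ by unitaries $v_i\in C_i$ does not change $[u_P]$, because $u_{vPv^*}=vu_Pv^*$.
\item[(iv)] If $P_{i,x}\le e_i$ and $P'_{i,x}\le1-e_i$ for projections $e_i\in C_i$, then $u_{P+P'}=u_Pu_{P'}$. So $[u_{P+P'}]=[u_P]+[u_{P'}]$.
\end{enumerate}

\noindent\emph{Step 2: the deformation.}
Choose $R$ such that $d(x,x')\le r_0$ implies $d(p(x),p(x'))\le R$. Apply Definition \ref{SA} to $R,\e$ and the sets $F_i=p(Z_i)$. We obtain a single number $S$, even integers $m_i$, maps $h_{i,y}$, and open sets $U_{i,y}\subset\IS^{m_i}$.

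For even $m$, let $\gamma_1,\dots,\gamma_{m+1}$ be anticommuting self-adjoint unitary matrices of size $2^{m/2}$. The Bott projection on $\IS^m$ is $b(v)=\frac12(1+\sum_jv_j\gamma_j)$. The class $[b]-[b(*)]$ generates $\widetilde K^0(\IS^m)$ \cite{ABS}, and $\|b(v)-b(v')\|=|v-v'|/2$ in every dimension. Put
$$e_{i,x}(s)=b\circ h_{i,p(x)}(s,\cdot),\qquad x\in Z_i,\ s\in[0,1].$$
Since $Z_i$ is finite, there is $n_i\ge2$ such that $\|e_{i,x}(s)-e_{i,x}(s')\|\le1/10$ for all $x\in Z_i$ and $|s-s'|\le1/n_i$. Let $k_i=2^{m_i/2}n_i$ and $C_i=C(\IS^{m_i},M_{k_i})$. Consider the projections
\begin{align*}
P^s_{i,x}&=\diag\big(e_{i,x}(s),0,\dots,0\big)\qquad(s=0,1),\\
P'_{i,x}&=\diag\big(0,e_{i,x}(\tfrac1{n_i}),\dots,e_{i,x}(\tfrac{n_i-1}{n_i})\big),\\
Q_{i,x}&=\diag\big(b(*),0,\dots,0\big).
\end{align*}
The norm of a block diagonal matrix is the largest norm of a block. So these families, and the families $P^s+P'$, are flat by Definition \ref{SA}(1). After a cyclic permutation of the blocks, $P^1+P'$ is within $1/10$ of $P^0+P'$. Rules (ii)--(iv) give $[u_{P^1}]+[u_{P'}]=[u_{P^0}]+[u_{P'}]$. This is the stacking trick of \cite[Section 12.6]{WY}. By rule (i) and Definition \ref{SA}(2),
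\begin{equation}\label{deform}
[u_{P^1}]-[u_Q]=z\times P^0-z\times Q,
\end{equation}
and $[P^0_i]-[Q_i]$ generates $\widetilde K^0(\IS^{m_i})$. By Lemma \ref{Bott}, it remains to show that the left side of \eqref{deform} vanishes.

\medskip
\noindent\emph{Step 3: the twisted algebras.}
Regard $T\in\B[\bZ\ox\bC]$ as a family of functions $w\mapsto T_i(w)$ on the spheres $\IS^{m_i}$. Let $O=(O_i)$ be a family of open sets $O_i\subset\bigcup_yU_{i,y}$. Define $\T_O$ to be the set of $T$ such that:
\begin{itemize}
\item $T_i(w)=0$ for $w\notin O_i$;
\item there is $r$ such that $T_i(w)$ is supported in $p^{-1}(B(y,r))$ for all $i$, all $y\in F_i$ and all $w\in U_{i,y}$.
\end{itemize}
Since $p$ is uniformly expansive, $\T_O$ is a $*$-ideal. Clearly $\T_O\cap\T_{O'}=\T_{O\cap O'}$.

Partition $Y$ into $S$-separated sets $Y_1,\dots,Y_l$, and put $U^\nu_i=\bigcup_{y\in F_i\cap Y_\nu}U_{i,y}$. This union is disjoint by Definition \ref{SA}(3). Suppose that $O_i\subset U_i^\nu$ for all $i$ and a fixed $\nu$. Define
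$$\bZ^r=\Big(Z_i\cap p^{-1}(B(y,r)),\ A_i\ox C_0(O_i\cap U_{i,y},M_{k_i})\Big)_{i\in I,\ y\in F_i\cap Y_\nu}.$$
This is a finite system over $F_r(p)$. Summation over $y$ embeds $\B[\bZ^r]$ into $\B[\bZ\ox\bC]$. The embedding is isometric for the spatial norms, since the summands live on disjoint open sets. Its image lies in $\T_O$, because $U_{i,y}\cap U_{i,y'}\ne\emptyset$ implies $B(y,r)\subset B(y',r+S)$. Conversely, restricting an element of $\T_O$ to the sets $O_i\cap U_{i,y}$ shows that it comes from some $\B[\bZ^r]$. So the $\bZ^r$ exhaust $\T_O$, and $K_*(D_{\T_O})=0$ by Lemma \ref{ideals}(2).

Write $D_\nu$ for $D_{\T_O}$ with $O=U^\nu$. By Lemma \ref{ideals}(1), the preceding paragraph applies to every intersection of the $D_\nu$. Lemma \ref{ideals}(3) now gives
\begin{equation}\label{vanish}
K_*(D_1+\dots+D_l)=0.
\end{equation}

\noindent\emph{Step 4: conclusion.}
Write $P^1-Q=\sum_\nu\Theta^\nu$, where $\Theta^\nu_{i,x}$ equals $P^1_{i,x}-Q_{i,x}$ if $p(x)\in Y_\nu$ and is zero otherwise. The function $\Theta^\nu_{i,x}$ vanishes outside $U_{i,p(x)}\cap U_i^\nu$. In particular, if $w\in U_{i,y}$ and $\Theta^\nu_{i,x}(w)\ne0$, then $d(p(x),y)\le S$. It follows that $\Theta^\nu\B[\bZ\ox\bC]\subset\T_{U^\nu}$. By continuity and by taking adjoints, $\Theta^\nu(a\ox1)$ and $(a\ox1)\Theta^\nu$ lie in $D_\nu$. Hence
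$$u_{P^1}-u_Q=(P^1-Q)(a\ox1)P^1+Q(a\ox1)(P^1-Q)\ \in\ D_1+\dots+D_l.$$
So $u_{P^1}u_Q^{-1}$ is an invertible element of $1+\sum_\nu D_\nu$, and its class is zero by \eqref{vanish}. Equation \eqref{deform} and Lemma \ref{Bott} give $z=0$.
\end{proof}

\section{The proof of the main theorem for uniform Roe algebras}

We work with second countable models of the coarse groupoid, as in \cite[Section 3]{STY}. Let $X$ be a space and put $\Delta_r=\{(x,x'):d(x,x')\le r\}$. A \emph{controlled set} is a subset of some $\Delta_r$.

\begin{Def}
A \emph{model} for $X$ is a countable collection $\R$ of controlled sets which is closed under finite unions, differences, composition and inversion, and which contains:
\begin{enumerate}
\item[(1)] every $\Delta_r$, $r\in\IN$, and every finite controlled set;
\item[(2)] for each $r$, the diagonals of the parts of some finite partition of $X$ into $r$-separated sets.
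\end{enumerate}
\end{Def}

Every countable collection of controlled sets lies in a model. Let $G_\R$ be the Stone dual of the Boolean ring $\R$. It contains $\bigcup_r\Delta_r$ as a dense set of isolated points, and its compact open sets are the closures of the members of $\R$. By (2), each member of $\R$ is a finite disjoint union of graphs of partial bijections in $\R$, each of which either lies in the diagonal or has disjoint domain and range. So $G_\R$ is the groupoid of germs of these partial bijections. It is second countable, locally compact, Hausdorff, \'etale and principal. Its unit space is compact and contains $X$ as a dense invariant subset.

Restriction to $\bigcup_r\Delta_r$ embeds $C_c(G_\R)$ into the algebraic uniform Roe algebra $\IC_u[X]$. Since $X$ is dense in the unit space, the reduced norm is the norm on $\ell^2(X)$. A real function $\psi$ which is bounded on each $\Delta_r$ extends continuously to $G_\R$ as soon as $\R$ contains the sets $\Delta_r\cap\{\psi>t\}$ for $t\in\mathbb Q$. Hence $\IC_u[X]$ is the directed union of the algebras $C_c(G_\R)$, and
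\begin{equation}\label{limit}
C^*_{u,\max}(X)=\varinjlim_\R C^*_{\max}(G_\R),\qquad C^*_u(X)=\varinjlim_\R C^*_r(G_\R).
\end{equation}

\begin{Def}
A space $X$ is \emph{$K$-tame} if it has a model $\R_0$ such that, for every model $\R\supset\R_0$ and every separable $G_\R$-$C^*$-algebra $A$, the quotient map
$$\lambda_A:A\rtimes_{\max}G_\R\to A\rtimes_rG_\R$$
induces an isomorphism on $K$-theory.
\end{Def}

The analogue of Theorem \ref{fibering} involves only the fibres over points.

\begin{Thm}\label{ufibering}
Let $p:X\to Y$ be a uniformly expansive map of spaces. If $Y$ is CE and $F_0(p)$ is $K$-tame, then $X$ is $K$-tame.
\end{Thm}

We use the following theorem of Tu \cite{Tu}; see also \cite[Theorem 1.21]{PY}.

\begin{Thm}[J.-L. Tu]\label{Tu}
Let $\cH$ be a second countable, locally compact, Hausdorff \'etale groupoid with compact unit space. Suppose that $\cH$ carries a proper continuous function which is conditionally of negative type. Then there are a second countable, locally compact, proper $\cH$-space $Z$ and a separable $\cH\ltimes Z$-$C^*$-algebra $\mathcal A$ which is $KK^{\cH}$-equivalent to $C(\cH^{(0)})$.
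\end{Thm}

\begin{proof}[Proof of Theorem \ref{ufibering}]
\emph{Step 1: the groupoids.}
Let $f$ be a coarse embedding of $Y$ into Hilbert space. Choose a model $\R_Y$ for $Y$ such that $\|f(y)-f(y')\|^2$ extends continuously to $\cH=G_{\R_Y}$. By density, the extension is conditionally of negative type. It is proper, since it is at least $\rho_-(r)^2$ outside the compact set $\overline{\Delta_r}$. Let $Z$ and $\mathcal A$ be given by Theorem \ref{Tu}.

The space $F_0(p)$ has underlying set $X$. Its controlled sets are those of $X$ which lie in $E_p=\{(x,x'):p(x)=p(x')\}$. Let $\R_0'$ be a model witnessing that $F_0(p)$ is $K$-tame. Choose a model $\R_0$ for $X$ which contains $\R_0'$ and all the sets
$$\Delta_r\cap(p\times p)^{-1}(E),\qquad r\in\IN,\ E\in\R_Y.$$

Let $\R\supset\R_0$ be a model and put $\G=G_\R$. The map $p\times p$ sends each $\Delta_r$ into a controlled set, so by Stone duality it extends to a continuous map $c:\G\to\cH$. By density, $c$ is a homomorphism. Its kernel $\mathcal N=c^{-1}(\cH^{(0)})$ equals $G_{\R'}$, where $\R'=\{E\in\R:E\subset E_p\}$. This is a model for $F_0(p)$ containing $\R_0'$. Thus the quotient map induces an isomorphism on $K$-theory for every separable $\mathcal N$-algebra.

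\medskip
\noindent\emph{Step 2: change of coefficients.}
Let $A$ be a separable $\G$-algebra. Pullback along $c$ and tensoring with $A$ preserve Kasparov products \cite{LG}. So $A$ is $KK^\G$-equivalent to
$$A'=A\ox_{C(\G^{(0)})}c^*\mathcal A.$$
The maximal and reduced descent functors are compatible with the quotient maps. It therefore suffices to prove that $K_*(\ker\lambda_{A'})=0$. Note that $A'$ is a $\G\ltimes Z'$-algebra, where $Z'=\G^{(0)}\times_{\cH^{(0)}}Z$ and $g\cdot(s(g),z)=(r(g),c(g)z)$.

\medskip
\noindent\emph{Step 3: cutting and pasting.}
The non-units of $\cH\ltimes Z$ form a closed set. Its image in $Z\times Z$ is closed because the action is proper, and it misses the diagonal because $\cH$ is principal. So $Z$ has a countable cover by open sets $U_n$ such that $z,hz\in U_n$ forces $h$ to be a unit. Let $U_n'\subset Z'$ be the preimage of $U_n$, and put $V_n=\G U_n'$.

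For an invariant open set $V\subset Z'$, put $A'_V=C_0(V)A'$. The maximal and reduced crossed products of $A'_V$ are ideals in those of $A'$. Hence
$$J_V:=\ker\lambda_{A'_V}=(A'_V\rtimes_{\max}\G)\cap\ker\lambda_{A'}.$$
It follows that $J_V\cap J_{V'}=J_{V\cap V'}$, and that $\sum_nJ_{V_n}$ is dense in $\ker\lambda_{A'}$. By Lemma \ref{ideals}(3) and the continuity of $K$-theory, it is enough to show that $K_*(J_V)=0$ whenever $V\subset V_n$ for some $n$.

In that case the open set $O=V\cap U_n'$ meets every orbit in $V$. It is $\mathcal N$-invariant, and the choice of $U_n$ gives
$$(\G\ltimes V)|_O=\mathcal N\ltimes O.$$
By the equivalence theorems \cite{MW,SiW}, $A'_V\rtimes\G$ is Morita equivalent to $(C_0(O)A')\rtimes\mathcal N$ in both completions, and the reduced imprimitivity bimodule is a quotient of the maximal one. So $J_V$ is Morita equivalent to the kernel of the quotient map for the separable $\mathcal N$-algebra $C_0(O)A'$. By Step 1, this kernel has zero $K$-theory.
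\end{proof}

\begin{proof}[Proof of Theorem \ref{mainCE}]
Hilbert space has Property (H), so the statement for Roe algebras is contained in Theorem \ref{mainH}.

If the finite distances in a space are bounded, then each $G_\R$ is compact and hence amenable, so the space is $K$-tame. By Theorem \ref{ufibering}, every poly-CE space $X$ is $K$-tame. Take $A=C(G_\R^{(0)})$ and pass to the limit in \eqref{limit}. We conclude that $\lambda_*:K_*(C^*_{u,\max}(X))\to K_*(C^*_u(X))$ is an isomorphism.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AGS} G. Arzhantseva, E. Guentner, J. \v{S}pakula, Coarse non-amenability and coarse embeddings, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{AT} G. Arzhantseva, R. Tessera, Relative expanders, \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{ABS} M. Atiyah, R. Bott, A. Shapiro, Clifford modules, \emph{Topology} 3, suppl. 1 (1964).

\bibitem{BGL} B. Braga, C. Gartland, G. Lancien, P. Motakis, E. Perneck\'a, Th. Schlumprecht, Expanders prevent Property (H), arXiv:2609.22416.

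\bibitem{CE} J. Chabert, S. Echterhoff, Permanence properties of the Baum--Connes conjecture, \emph{Doc. Math.} 6 (2001).

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, A new approach to strong convergence, arXiv:2405.16026.

\bibitem{CWY} X. Chen, Q. Wang, G. Yu, The coarse Novikov conjecture and Banach spaces with Property (H), \emph{J. Funct. Anal.} 268 (2015).

\bibitem{ChW} Q. Cheng, Q. Wang, On Banach spaces with Kasparov and Yu's Property (H), \emph{J. Math. Anal. Appl.} 457 (2018).

\bibitem{CWZ} Q. Cheng, Y. Wang, Y. Zhang, Uniform embeddings of Banach space spheres into Hilbert spaces and Property (H), arXiv:2610.06543.

\bibitem{Cuntz} J. Cuntz, $K$-theoretic amenability for discrete groups, \emph{J. Reine Angew. Math.} 344 (1983).

\bibitem{DaG} M. Dadarlat, E. Guentner, Constructions preserving Hilbert space uniform embeddability of discrete groups, \emph{Trans. Amer. Math. Soc.} 355 (2003).

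\bibitem{DG} J. Deng, L. Guo, Twisted Roe algebras and their $K$-theory, arXiv:2409.16556.

\bibitem{GWY} S. Gong, J. Wu, G. Yu, The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces, \emph{Geom. Funct. Anal.} 31 (2021).

\bibitem{GLW} L. Guo, K. Li, Q. Wang, $K$-theory of ghostly ideals for $\ell^p$-coarsely embeddable spaces, arXiv:2511.22438.

\bibitem{GLWZ} L. Guo, Z. Luo, Q. Wang, Y. Zhang, $K$-theory of the maximal and reduced Roe algebras of metric spaces with A-by-CE coarse fibrations, arXiv:2110.15624.

\bibitem{GWZ} L. Guo, Q. Wang, C. Zhang, The maximal coarse Baum--Connes conjecture for spaces that admit an A-by-FCE coarse fibration structure, arXiv:2408.06660.

\bibitem{HK} N. Higson, G. Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, \emph{Invent. Math.} 144 (2001).

\bibitem{KY} G. Kasparov, G. Yu, The Novikov conjecture and geometry of Banach spaces, \emph{Geom. Topol.} 16 (2012).

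\bibitem{LG} P.-Y. Le Gall, Th\'eorie de Kasparov \'equivariante et groupo\"{\i}des I, \emph{$K$-Theory} 16 (1999).

\bibitem{MW} P. Muhly, D. Williams, \emph{Renault's equivalence theorem for groupoid crossed products}, NYJM Monographs 3, 2008.

\bibitem{PY} V. Proietti, M. Yamashita, Homology and $K$-theory of dynamical systems I. Torsion-free ample groupoids, arXiv:2006.08028.

\bibitem{QR} Y. Qiao, J. Roe, On the localization algebra of Guoliang Yu, \emph{Forum Math.} 22 (2010).

\bibitem{ShW} L. Shan, Q. Wang, The coarse geometric Novikov conjecture for subspaces of non-positively curved manifolds, \emph{J. Funct. Anal.} 248 (2007).

\bibitem{SiW} A. Sims, D. Williams, An equivalence theorem for reduced Fell bundle $C^*$-algebras, \emph{New York J. Math.} 19 (2013).

\bibitem{STY} G. Skandalis, J.-L. Tu, G. Yu, The coarse Baum--Connes conjecture and groupoids, \emph{Topology} 41 (2002).

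\bibitem{SpW} J. \v{S}pakula, R. Willett, Maximal and reduced Roe algebras of coarsely embeddable spaces, \emph{J. Reine Angew. Math.} 678 (2013).

\bibitem{TY} G. Tian, G. Yu, Embedding complexity into the universal Banach space and the strong Novikov conjecture, arXiv:2605.12930.

\bibitem{Tu} J.-L. Tu, La conjecture de Baum--Connes pour les feuilletages moyennables, \emph{$K$-Theory} 17 (1999).

\bibitem{WXYZ} J. Wang, Z. Xie, G. Yu, B. Zhu, $\ell^p$-coarse Baum--Connes conjecture for $\ell^q$-coarse embeddable spaces, arXiv:2411.15070.

\bibitem{WY12} R. Willett, G. Yu, Higher index theory for certain expanders and Gromov monster groups I, II, \emph{Adv. Math.} 229 (2012).

\bibitem{WY} R. Willett, G. Yu, \emph{Higher Index Theory}, Cambridge University Press, 2020.

\bibitem{Yu97} G. Yu, Localization algebras and the coarse Baum--Connes conjecture, \emph{$K$-Theory} 11 (1997).

\bibitem{Yu00} G. Yu, The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space, \emph{Invent. Math.} 139 (2000).

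\end{thebibliography}

\end{document}
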